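# Stable homology of congruence subgroups over arbitrary rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the stable homology of the congruence subgroup $\mathrm{GL}_n(R,I)$ for every ring $R$ and every proper ideal $I$, in degree $k$, with any coefficients on which $k!$ is invertible. The answer depends only on the $K$-theory and the bar complex of the non-unital ring $I$, and it yields a closed formula for the character polynomials. At all primes, we show that the same two invariants decide whether the homology is finitely generated and which maps of ideals induce homology isomorphisms.

**Contents.** 1. Introduction. 2. VIC-modules. 3. Congruence subgroups. 4. Applications.

## 1 Introduction

The homology of congruence subgroups of general linear groups is representation stable, and the known stable ranges are now linear in the homological degree [Pu, CEFN, CE, CMNR, GL, Ba]. These theorems show that $H_k(\mathrm{GL}_n(R,I))$ is assembled from finitely many groups that do not depend on $n$. They do not say what those groups are. This paper identifies them.

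1. Away from the primes $p\le k$, we determine
   - the stable homology in degree $k$, in **Theorem A**,
   - its character polynomial, in **Theorem B**.
2. At all primes, we characterize
   - when the stable homology is finitely generated, in **Theorem C**,
   - which maps of ideals preserve it, in **Theorem D**.
3. We apply these results to polynomial rings, to Bass's finite generation conjecture, and to group rings, in **Corollaries E, F, G**.

**Notation.** Throughout, $I$ is a proper two-sided ideal in a unital ring $R$. The group
$$\Gamma_n=\Gamma_n(I):=\ker\big(\mathrm{GL}_n(R)\to \mathrm{GL}_n(R/I)\big)$$
depends only on the non-unital ring $I$. Let $A:=\mathbb Z\oplus I$ be the unitalization of $I$. Then $\mathrm{GL}_n(A)=\Gamma_n\rtimes \mathrm{GL}_n(\mathbb Z)$, so $\mathrm{GL}_n(\mathbb Z)$ acts on the homology of $\Gamma_n$. We allow $n=\infty$, meaning the union over finite $n$. We write $\operatorname{sr}(R)$ for the stable rank, normalized as in [Ba]. Undecorated tensor products are over $\mathbb Z$.

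**Two invariants of $I$.** Let $K(I)$ be the homotopy fiber of $B\mathrm{GL}(A)^+\to B\mathrm{GL}(\mathbb Z)^+$. It is a connected infinite loop space with homotopy groups
$$K_j(I)=\ker\big(K_j(A)\to K_j(\mathbb Z)\big),\qquad j\ge1 .$$
Let $B(I)$ be a complex of free abelian groups in positive degrees with
$$\mathbb Z\otimes^{\mathbf L}_A\mathbb Z\simeq \mathbb Z\oplus B(I).$$
Thus $H_j(B(I))=\operatorname{Tor}^A_j(\mathbb Z,\mathbb Z)$ for $j\geq1$, and $H_1(B(I))=I/I^2$. For an abelian group $\mathcal A$ we set
$$M_{k,m}:=H_k\big(C_*(K(I))\otimes B(I)^{\otimes m}\otimes\mathcal A\big).$$
The symmetric group $\mathfrak S_m$ acts on $M_{k,m}$ by permuting the factors $B(I)$ with Koszul signs. Note that $M_{k,m}=0$ for $m>k$.

**Traceless tensors.** We write
$$T^{a,b}_n:=(\mathbb Z^n)^{\otimes a}\otimes\big((\mathbb Z^n)^*\big)^{\otimes b},$$
and $T_n^{[a,b]}\subseteq T_n^{a,b}$ for the common kernel of the $ab$ contractions. For instance $T_n^{[1,1]}=\mathfrak{sl}_n(\mathbb Z)$. The group $\mathfrak S_m$ acts on $T_n^{[m,m]}$ by permuting the vectors and the covectors simultaneously.

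### 1.1 The stable homology

**Theorem A.** *Let $k\ge1$, and let $\mathcal A$ be an abelian group on which $k!$ acts invertibly. Suppose either that $n=\infty$, or that $\operatorname{sr}(R)\le s$ and $n\ge 4k+2s+1$. Then there is a filtration*
$$H_k(\mathrm{GL}_n(R,I);\mathcal A)=F^0\supseteq F^1\supseteq\dots\supseteq F^{k+1}=0$$
*by $\mathrm{GL}_n(\mathbb Z)$-submodules, compatible with stabilization in $n$, such that*
$$F^m/F^{m+1}\;\cong\;\big(T_n^{[m,m]}\otimes M_{k,m}\big)_{\mathfrak S_m}\qquad(0\le m\le k).$$

No finiteness, commutativity or flatness assumption is made on $I$.

**Example 1.1.** For $k=1$, Theorem A gives the exact sequence
$$0\to\mathfrak{sl}_n(\mathbb Z)\otimes I/I^2\to H_1(\Gamma_n;\mathbb Z)\to K_1(I)\to0 .$$
For $k=2$, after inverting $2$, the three graded pieces are
$$H_2(K(I)),\qquad \mathfrak{sl}_n(\mathbb Z)\otimes\big(\operatorname{Tor}_2^A(\mathbb Z,\mathbb Z)\oplus (K_1(I)\otimes I/I^2)\big),\qquad \big(T_n^{[2,2]}\otimes (I/I^2)^{\otimes2}\otimes\operatorname{sgn}\big)_{\mathfrak S_2}.$$

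**Remark 1.2 (Earlier work).** The closest previous results that we know are the following.

- Djament [Dj17] proved, for every $I$, that $H_k(\Gamma_\bullet)$ is weakly polynomial of degree $\le2k$, and he computed it modulo functors of lower degree. This corresponds to the piece $m=k$ of Theorem A. He also has a refinement for ideals whose first few Tor groups vanish.
- When $B(I)$ is acyclic, the relation between $\Gamma_\infty$ and $K(I)$ is the subject of the excision theorems of Suslin–Wodzicki [SW] and Suslin [Su].
- For $R=\mathbb Z$ and $I=(p^r)$, the stable mod $p$ homology was computed by Lee–Szczarba [LS] in degree $1$ and by Calegari [Ca] in degree $2$. Randal-Williams [RW] computed it in degrees $<p-1$, together with the cohomology ring structure.
- For the Lie algebra $\mathfrak{gl}_n(I)$ in characteristic zero, the analogous formula is due to Hanlon [Ha], with cyclic homology in place of $K$-theory. Cortiñas [Co] used it in his study of excision.

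### 1.2 Character polynomials

Given a field $\mathbb F$, we set
$$\kappa(t):=\sum_j\dim H_j(K(I);\mathbb F)\,(-t)^j,\qquad b(t):=\sum_j\dim \operatorname{Tor}_j^A(\mathbb Z,\mathbb F)\,(-t)^j .$$

**Theorem B.** *Let $\mathbb F$ be a field in which $k!\ne0$, and suppose that the coefficients of $\kappa$ and $b$ are finite in degrees $\le k$. Let $\operatorname{sr}(R)\le s$ and $n\ge4k+2s+1$. Let $g\in\mathrm{GL}_n(\mathbb Z)$ have finite order invertible in $\mathbb F$, and write $\chi_j$ for the (Brauer) character of $H_j(\mathrm{GL}_n(R,I);\mathbb F)$. Then, modulo $t^{k+1}$,*
$$\sum_j\chi_j(g)\,(-t)^j\;\equiv\;\frac{\kappa(t)}{\prod_{r\ge1}b(t^r)}\;\exp\Bigg(\sum_{r\ge1}\frac{\operatorname{tr}(g^r)\operatorname{tr}(g^{-r})}{r}\Big(1-\frac1{b(t^r)}\Big)\Bigg).$$

For a permutation with $X_j$ cycles of length $j$ we have $\operatorname{tr}(g^{\pm r})=\sum_{j\mid r}jX_j$. So Theorem B evaluates the character polynomials whose existence is shown in [Ba]. Writing $1/b(t)=1+\sum_{j\geq 1} c_jt^j$ and taking $g=1$, we get the Betti numbers:
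$$\sum_j\dim H_j(\Gamma_n;\mathbb F)\,(-t)^j\equiv\kappa(t)\prod_{j\ge1}\frac{(1-t^j)^{c_jn^2}}{b(t^j)}\pmod{t^{k+1}}.\tag{1}$$

**Example 1.3.** Take $I=(\varepsilon)\subset\mathbb Z[\varepsilon]/(\varepsilon^2)$ and $\mathbb F=\mathbb Q$. Then $\Gamma_n=\mathbb Z^{n^2}$ and $b(t)=1/(1+t)$. The series $\kappa$ has finite coefficients by Theorem C below, and (1) forces
$$\kappa(t)=\prod_{j\ge1}(1+t^j)^{-1}=\prod_{j\text{ odd}}(1-t^j).$$
This recovers Soulé's theorem [So] that $K_j(I)$ has rank $1$ for odd $j$ and rank $0$ for even $j$.

### 1.3 Results at all primes

We do not obtain a closed formula for $H_k$ at the primes $p\le k$. At those primes we have the spectral sequences of Theorem 3.2, which suffice for the next two results.

**Theorem C.** *Let $\Lambda$ be a commutative noetherian ring, let $\operatorname{sr}(R)\le s$, and let $k\ge1$. The following are equivalent:*

1. *$H_j(\mathrm{GL}_n(R,I);\Lambda)$ is a finitely generated $\Lambda$-module for all $j\le k$ and all finite $n\ge4k+2s+1$.*
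2. *$H_j(K(I);\Lambda)$ and $\operatorname{Tor}^A_j(\mathbb Z,\Lambda)$ are finitely generated $\Lambda$-modules for all $j\le k$.*

We call a map **$k$-acyclic** if on integral homology it is bijective in degrees $<k$ and surjective in degree $k$.

**Theorem D.** *Let $I\to J$ be a homomorphism of non-unital rings. Then $\Gamma_\infty(I)\to\Gamma_\infty(J)$ is $k$-acyclic if and only if both $K(I)\to K(J)$ and $B(I)\to B(J)$ are $k$-acyclic.*

### 1.4 Applications

**Corollary E.** *Let $R=\mathbb Z[x_1,\dots,x_d]$, $I=(x_1,\dots,x_d)$ and $n\ge4k+2d+5$. Then $H_k(\mathrm{GL}_n(R,I);\mathbb Z)$ is finitely generated and has no $p$-torsion for $p>k$. Its rank is the coefficient of $(-t)^k$ in*
$$\prod_{j\ge1}(1-t^j)^{\binom{j+d-1}{j}n^2-d}.$$

**Corollary F.** *Let $R$ be a finitely generated commutative ring and $I$ the kernel of a ring homomorphism $R\to\mathbb Z$. Then the groups $H_j(\mathrm{GL}_n(R,I);\mathbb Z)$ with $j\le k$ are finitely generated for all large $n$ if and only if $K_1(R),\dots,K_k(R)$ are finitely generated.*

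For regular $R$, the last condition is Bass's conjecture in these degrees.

**Corollary G.** *Let $G$ be the group of a knot in $S^3$, and let $I_G\subset\mathbb Z[G]$ be the augmentation ideal. Then abelianization induces an isomorphism*
$$H_*\big(\mathrm{GL}_\infty(\mathbb Z[G],I_G);\mathbb Z\big)\cong H_*\big(\mathrm{GL}_\infty(\mathbb Z[t^{\pm1}],(t-1));\mathbb Z\big).$$

**Remark 1.4 (Method).** We recover a module from its homology with twisted coefficients. This strategy is borrowed from Kupers–Randal-Williams [KRW] and Randal-Williams [RW]. The comparison of congruence subgroups with functor homology goes back to Djament [Dj17]. What we add is that traceless tensors are orthogonal, in a range, for the homology of the category $\mathrm{VIC}(\mathbb Z)$ (Corollary 2.6). This lets us reconstruct a polynomial module one degree at a time (Proposition 2.8), without semisimplicity or finiteness hypotheses.

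## 2 VIC-modules

### 2.1 Preliminaries

In this section $A=\mathbb Z\oplus I$, where $I=0$ is allowed. The category $\mathrm{VIC}(A)$ has the finitely generated free $A$-modules as objects. A morphism $W\to W'$ is a pair of linear maps $f\colon W\to W'$ and $r\colon W'\to W$ with $rf=\mathrm{id}$ and $\ker r$ free. Direct sum makes $\mathrm{VIC}(A)$ symmetric monoidal, and $0$ is an initial object.

A **$\mathrm{VIC}(A)$-module** $X$ is a functor from $\mathrm{VIC}(A)$ to abelian groups. We write $X_n:=X(A^n)$ and $X_\infty:=\operatorname{colim}_n X_n$, and we call $X$ **torsion** if $X_\infty=0$. We write $C_*(\mathcal C;X)$ and $H_*(\mathcal C;X)$ for the chains and the homology of a category $\mathcal C$ with coefficients in a functor $X$.

We abbreviate $\mathrm{VIC}:=\mathrm{VIC}(\mathbb Z)$. The tensors $T^{a,b}$ and $T^{[a,b]}$ are VIC-modules, and we pull them back to $\mathrm{VIC}(A)$ along $A\to\mathbb Z$. Every VIC-module has an underlying FI-module.

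**Polynomial modules.** For a VIC-module $X$, let $\Delta X$ be the cokernel of $X\to X(-\oplus\mathbb Z)$. We say that $X$ has **degree $\le d$** if $\Delta^{d+1}X$ is torsion, and that $X$ is **polynomial** if this holds for some $d$. The degree is the stable degree of the underlying FI-module in the sense of [CMNR, Ba]. The functor $X\mapsto(\Delta^dX)_\infty$ is exact. Hence the modules of degree $\le d$ are closed under submodules, quotients, extensions and direct sums [DV19].

**Theorem 2.1 (Djament–Vespa [DV19]).** *Let $Y$ be a VIC-module of degree $\le d$ with values in $\Lambda$-modules, where $\Lambda$ is a commutative ring. There are $\Lambda[\mathfrak S_a\times\mathfrak S_b]$-modules $N_{a,b}$, for $a+b=d$, such that*
$$Y\cong\bigoplus_{a+b=d}(T^{a,b}\otimes N_{a,b})_{\mathfrak S_a\times\mathfrak S_b}$$
*in the Serre quotient by the modules of degree $<d$.*

This is the main theorem of [DV19] for the category of hermitian objects in $\mathbf{ab}\times\mathbf{ab}^{\mathrm{op}}$, which is VIC, combined with the classical description of a polynomial functor by its top cross effect. Here $\mathbf{ab}$ is the category of finitely generated free abelian groups.

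For $a+b=d$ we have $(\Delta^dT^{a,b})_\infty=\mathbb Z[\mathfrak S_d]$, on which $G=\mathfrak S_a\times\mathfrak S_b$ acts freely. It follows that the following modules have degree $<d$:

- the kernel and cokernel of the norm map $(T^{a,b}\otimes N)_G\to(T^{a,b}\otimes N)^G$,
- the modules $H_j(G;T^{a,b}\otimes N)$ for $j>0$.

**Stable group homology.** Let $A_0$ be either $A$ or $\mathbb Z$, and let $\rho\colon A\to A_0$ be the identity or the augmentation. We define two categories with objects $0,1,2,\dots$, whose morphisms $m\to n$ for $m\le n$ are
$$\mathcal N(m,n):=\mathrm{GL}_n(A),\qquad \mathcal E(A,A_0)(m,n):=\mathrm{GL}_n(A)\big/\big(1_m\oplus\mathrm{GL}_{n-m}(A_0)\big).$$
In both, composition is $h\circ g=h(g\oplus1)$. Then $\mathcal E(A,A)$ is a skeleton of $\mathrm{VIC}(A)$, and $H_*(\mathcal N;X)=H_*(\mathrm{GL}_\infty(A);X_\infty)$. The next lemma is a variant of a result of Djament–Vespa [DV10], with the same proof.

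**Lemma 2.2.** *For every functor $X$ from $\mathcal E(A,A_0)$ to abelian groups, the functor $g\mapsto(\rho(g),[g])$ induces an isomorphism*
$$H_*(\mathcal N;X)\xrightarrow{\ \cong\ }H_*\big(\mathrm{GL}_\infty(A_0)\times\mathcal E(A,A_0);X\big).$$
*In particular, torsion $\mathrm{VIC}(A)$-modules have zero homology.*

*Proof.* The chain complexes on both sides are exact in $X$ and commute with direct sums. So we may assume that $X$ is the linearization of the functor represented by $m$. By Shapiro's lemma, the map is then induced by the inclusion $1_m\oplus\mathrm{GL}_\infty(A_0)\subset\mathrm{GL}_\infty(A_0)$. This inclusion is a homology isomorphism, because on each $\mathrm{GL}_n(A_0)$ it is conjugate to the standard one. The last claim follows because $H_*(\mathrm{VIC}(A);X)$ is a direct summand of the right side. ∎

### 2.2 Homology with coefficients in tensors

We write $\Theta(A):=C_*(\mathrm{VIC}(A);T^{1,1})$. The following statement assembles known theorems.

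**Theorem 2.3.**

1. *If $a\ne b$, then $H_*(\mathrm{VIC}(A);T^{a,b})=0$.*
2. *The direct sum functor induces a quasi-isomorphism*
$$\bigoplus_{\sigma\in\mathfrak S_a}\Theta(A)^{\otimes a}\to C_*(\mathrm{VIC}(A);T^{a,a}),$$
*where $\sigma$ records how the vector slots are paired with the covector slots.*
3. *We have $\Theta(A)\simeq\Theta(\mathbb Z)\otimes(\mathbb Z\oplus B(I))$, naturally in $I$ on homology. The nonzero homology of $\Theta(\mathbb Z)$ is $\mathbb Z$ in degree $0$ and $\mathbb Z/i$ in degree $2i-1$.*

*Proof.* Let $\mathbf P$ be the category of finitely generated free $A$-modules. Scorichenko's theorem [FP, Dj12] states that for every ring $A$ and every polynomial bifunctor $F$ on $\mathbf P^{\mathrm{op}}\times\mathbf P$, the natural map from $H_*(\mathrm{GL}_\infty(A);F_\infty)$ to the Hochschild homology $HH_*(\mathrm{GL}_\infty(A)\times\mathbf P;F)$ is an isomorphism. By Lemma 2.2, the natural map
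$$H_*(\mathrm{VIC}(A);F)\to HH_*(\mathbf P;F)$$
is therefore an isomorphism. It is compatible with the direct sum functors.

Let $E(W)=W\otimes_A\mathbb Z$, and let $E^*$ be its dual. For $F=T^{a,b}$ the target is $\operatorname{Tor}^{\mathbf P}_*\big((E^*)^{\otimes b},E^{\otimes a}\big)$. The adjunction between the direct sum functor $\mathbf P^a\to\mathbf P$ and the diagonal splits this into a sum indexed by the maps $\{1,\dots,b\}\to\{1,\dots,a\}$. Pirashvili's vanishing lemma kills every summand not indexed by a bijection; see [FFSS, §1] for this standard argument. This gives (1) and (2).

By Pirashvili–Waldhausen [PW], the groups $HH_*(\mathbf P;T^{1,1})$ are the topological Hochschild homology groups $THH_*(A;\mathbb Z)$. Cyclic invariance gives
$$THH(A;\mathbb Z)\simeq THH(\mathbb Z;\mathbb Z\otimes_A^{\mathbf L}\mathbb Z)\simeq THH(\mathbb Z)\otimes^{\mathbf L}_{\mathbb Z}(\mathbb Z\otimes_A^{\mathbf L}\mathbb Z).$$
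The groups $THH_*(\mathbb Z)$ are Bökstedt's [Bö]. This gives (3). ∎

**Matchings.** From now on we also index tensor slots by finite sets $S,S'$. A **matching** is a subset $\mu\subseteq S\times S'$ on which both projections are injective. We write $T^{S-\mu,S'-\mu}$ for the tensors on the unmatched slots. The contractions $c_{ij}$ define a cochain complex
$$C^\bullet_{S,S'}\colon\quad T^{S,S'}\to\bigoplus_{|\mu|=1}T^{S-\mu,S'-\mu}\otimes\det(\mathbb Z^\mu)\to\bigoplus_{|\mu|=2}T^{S-\mu,S'-\mu}\otimes\det(\mathbb Z^\mu)\to\cdots$$
whose zeroth cohomology is $T^{[S,S']}$.

**Lemma 2.4.** *In ranks $n\ge|S|+|S'|$, the augmented complex $0\to T^{[S,S']}\to C^\bullet_{S,S'}$ is split exact as a complex of abelian groups.*

*Proof.* Let $S=\{1,\dots,a\}$ and $S'=\{1,\dots,b\}$. The dual of $C^\bullet_{S,S'}$ is the multilinear part of the Koszul complex on the polynomials $f_{ij}=\sum_{l=1}^nx_{il}y_{jl}$.

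Give $x_{il}$ the weight $-(l-2i)^2$ and $y_{jl}$ the weight $-(l-2j)^2$. The unique term of largest weight in $f_{ij}$ is then $x_{i,i+j}\,y_{j,i+j}$. These monomials are pairwise coprime, so the $f_{ij}$ form a regular sequence over every field.

Hence $C^\bullet_{S,S'}$ is exact in positive degrees. It is a bounded complex of free abelian groups, so it splits. ∎

The next proof is modeled on the classification of $\mathrm{FI}\sharp$-modules by commuting idempotents in [CEF].

**Lemma 2.5.** *Fix a $\mathrm{VIC}(A)$-module $X$ and a degree $q$. Let $U_{S,S'}:=H_q(\mathrm{VIC}(A);X\otimes T^{S,S'})$, and let $U^0_{S,S'}\subseteq U_{S,S'}$ be the common kernel of the contractions. Then*
$$H_q(\mathrm{VIC}(A);X\otimes T^{[S,S']})\cong U^0_{S,S'},\qquad U_{S,S'}=\bigoplus_\mu\iota_\mu\big(U^0_{S-\mu,S'-\mu}\big),$$
*where $\mu$ runs over all matchings and the $\iota_\mu$ are the injections defined in the proof.*

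*Proof.* Consider the functor $W\mapsto W\oplus Ae$. Inserting $e$ in slot $i$ and $e^*$ in slot $j$ defines a map
$$\iota_{ij}\colon U_{S-i,S'-j}\to U_{S,S'}.$$
These maps satisfy the following relations.

- $c_{ij}\iota_{ij}=\mathrm{id}$, because the functor receives a natural transformation from the identity.
- $c_{i'j'}\iota_{ij}=0$ if $(i,j)$ and $(i',j')$ share exactly one slot, because $e$ and $e^*$ pair to zero with $W^*$ and $W$.
- If the two pairs are disjoint, then $\iota_{ij}$ commutes with $c_{i'j'}$. It also commutes with $\iota_{i'j'}$, by the symmetry of $\oplus$.

So the maps $\iota_{ij}c_{ij}$ are commuting idempotents, and two of them multiply to zero when their pairs share exactly one slot. Their joint eigenspaces are therefore indexed by matchings. Let $\iota_\mu$ and $c_\mu$ be the products of the $\iota_{ij}$ and of the $c_{ij}$ over $(i,j)\in\mu$. They are mutually inverse isomorphisms between $U^0_{S-\mu,S'-\mu}$ and the eigenspace of $\mu$. This proves the decomposition.

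Now apply $H_q(\mathrm{VIC}(A);X\otimes-)$ to each term of $C^\bullet_{S,S'}$. By the decomposition, the resulting complex is a direct sum over matchings $\nu$. The summand for $\nu$ is $U^0_{S-\nu,S'-\nu}$ tensored with the augmented cochain complex of the simplex with vertex set $\nu$. It is acyclic unless $\nu=\varnothing$.

By Lemma 2.4, the map $X\otimes T^{[S,S']}\to X\otimes C^\bullet_{S,S'}$ is a quasi-isomorphism modulo torsion, and torsion modules have zero homology. The hyperhomology spectral sequence now gives the first isomorphism. ∎

**The functors $\Phi$ and $\Psi$.** For a VIC-module $X$ we set
$$\Phi^{a,b}_q(X):=H_q(\mathrm{VIC};X\otimes T^{b,a}),\qquad\Psi^{a,b}_q(X):=H_q(\mathrm{VIC};X\otimes T^{[b,a]}).$$
These are homological functors that vanish on torsion modules. By Lemma 2.5,
$$\Phi_q^{a,b}(X)\cong\Psi_q^{a,b}(X)\ \oplus\ \big(\text{copies of }\Psi_q^{a-j,b-j}(X)\text{ with }j\ge1\big).\tag{2}$$

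Given an $\mathfrak S_m\times\mathfrak S_m$-module $N$, let $L_m(N)\subseteq T^{m,m}\otimes N$ be the submodule of invariant tensors that are killed by all contractions. By Lemma 2.4, in ranks $\ge2m$ it equals $(T^{[m,m]}\otimes N)^{\mathfrak S_m\times\mathfrak S_m}$.

The cycle $e\otimes e^*$ and the contraction split $\Theta(A)$ as $\mathbb Z\oplus\overline\Theta(A)$. By Theorem 2.3(3), the complex $\overline\Theta(A)$ has homology only in positive degrees.

**Corollary 2.6.**

1. *The complex $C_*(\mathrm{VIC}(A);T^{[a,b]})$ is acyclic if $a\neq b$. For $a=b=m$ it is quasi-isomorphic to $\bigoplus_{\sigma\in\mathfrak S_m}\overline\Theta(A)^{\otimes m}$, compatibly up to homotopy with the action of $\mathfrak S_m\times\mathfrak S_m$.*
2. *Let $m\le k$, and suppose $k!$ is invertible on $N$. For $q\le2k$ we have $\Psi^{a,b}_q(L_m(N))=0$ unless $q=0$ and $a=b=m$. In that case, the evaluation map $L_m(N)\otimes T^{m,m}\to N$ induces an isomorphism $\Psi_0^{m,m}(L_m(N))\cong N$.*

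*Proof.* (1) By Lemma 2.5, the homology with coefficients in $T^{[a,b]}$ is the quotient of the homology with coefficients in $T^{a,b}$ by the images of the $\iota_{ij}$. The map $\iota_{ij}$ is the product with the class of $e\otimes e^*$. Under Theorem 2.3(2), its image consists of the summands with $\sigma(i)=j$ whose $i$-th tensor factor is $\mathbb Z\subseteq\Theta(A)$. The claim follows.

(2) By Theorem 2.3(3), the complex $\overline\Theta(\mathbb Z)\otimes N$ has no homology in degrees $\le2k$. So in these degrees the homology
$$H_*(\mathrm{VIC};T^{m,m}\otimes T^{b,a}\otimes N)$$
is concentrated in degree $0$, where it equals $\bigoplus_\mu N e_\mu$. Here $\mu$ runs over the bijections between all vector slots and all covector slots. The class $e_\mu$ is that of a basis tensor which uses a different index for each pair of $\mu$. We have $c_{ij}e_\mu=e_{\mu-(i,j)}$ if $(i,j)\in\mu$, and $c_{ij}e_\mu=0$ otherwise.

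Apply Lemma 2.5 once to each of the two tensor factors. It shows that $\Psi^{a,b}_q(T^{[m,m]}\otimes N)$ vanishes for $0<q\le2k$. For $q=0$ it is the sum of the $Ne_\mu$ in which no pair of $\mu$ lies inside a single factor. Such $\mu$ exist only if $a=b=m$, and then they form a free transitive $\mathfrak S_m\times\mathfrak S_m$-set. Evaluation reads off the coefficient of one of them. Since $m!$ is invertible on $N$, taking invariants proves the claim. ∎

### 2.3 Detecting polynomial modules

Let $\Lambda$ be a commutative noetherian ring. We call a VIC-module of $\Lambda$-modules **finite** if it contains a finitely generated FI-submodule with torsion quotient. By noetherianity of FI-modules [CEFN], finite modules are closed under submodules, quotients and extensions. They are polynomial, and they are closed under tensoring with $T^{a,b}$.

**Proposition 2.7.** *Let $Y$ be a polynomial VIC-module.*

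1. *If $\Phi_0^{a,b}(Y)=0$ for all $a,b$, then $Y$ is torsion.*
2. *If $Y$ is finite, then every $\Phi_q^{a,b}(Y)$ is a finitely generated $\Lambda$-module.*
3. *If $Y$ takes values in $\Lambda$-modules and every $\Phi_0^{a,b}(Y)$ is finitely generated, then $Y$ is finite.*

*Proof.* In each part we argue by induction on the degree $d$ of $Y$. The case of torsion modules is trivial.

*Proof of (2).* It suffices to show that each $H_q(\mathrm{VIC};Y)$ is finitely generated. The $\Lambda$-module $(\Delta^dY)_\infty$ is finitely generated, so the modules $N_{a,b}$ of Theorem 2.1 are as well. By that theorem and induction, we may replace $Y$ by $(T^{a,b}\otimes N)_G$, where $G=\mathfrak S_a\times\mathfrak S_b$ and $N$ is finitely generated.

Consider the bar complex of $G$ with coefficients in $T^{a,b}\otimes N$. Its terms have finitely generated VIC-homology by Theorem 2.3. Its homology modules in positive degrees are finite of degree $<d$, so they have finitely generated VIC-homology by induction. Hence the same holds for its zeroth homology module, which is $Y$.

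*A nonzero submodule $Z\subseteq T^{a,b}\otimes N$ has degree exactly $a+b$.* Let $0\ne z\in Z(W)$. Choose covectors $\phi_1,\dots,\phi_a$ and vectors $w_1,\dots,w_b$ on which $z$ evaluates to a nonzero element of $N$. Consider the morphism $W\to W\oplus\mathbb Z^a\oplus\mathbb Z^b$ given by
$$f(w)=\big(w,(\phi_i(w))_i,0\big),\qquad r(w,u,v)=w+\textstyle\sum_j v_jw_j .$$
The image of $z$ has a nonzero coefficient at $e_1\otimes\dots\otimes e_a\otimes e_{a+1}^*\otimes\dots\otimes e_{a+b}^*$. This coefficient factors through $(\Delta^{a+b}(T^{a,b}\otimes N))_\infty$. So $\Delta^{a+b}Z$ is not torsion.

*Proof of (1) and (3).* In Theorem 2.1 we may replace coinvariants by invariants. The direct sum there then has no nonzero submodule of degree $<d$, by the previous paragraph. So we obtain a submodule $Y'\subseteq Y$ and a map
$$\varphi\colon Y'\to\bigoplus_{a+b=d}T^{a,b}\otimes N_{a,b}$$
such that $Y/Y'$ and $\ker\varphi$ have degree $<d$. Each component of $\varphi$ gives a natural map $Y'\otimes T^{b,a}\to N_{a,b}$, which factors through $\Phi_0^{a,b}(Y')$. Let $N'_{a,b}$ be its image. Then $\varphi$ lands in $\bigoplus T^{a,b}\otimes N'_{a,b}$.

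In the situation of (1), the quotient $Y/Y'$ is torsion by induction. So $\Phi_0^{a,b}(Y')=0$, and hence $\varphi=0$. Therefore $Y$ has degree $<d$, and it is torsion by induction.

In the situation of (3), the quotient $Y/Y'$ is finite by induction. By (2), each $\Phi_0^{a,b}(Y')$ is finitely generated, so the image of $\varphi$ is finite. By (2) again, each $\Phi_0^{a,b}(\ker\varphi)$ is finitely generated, so $\ker\varphi$ is finite by induction. Hence $Y$ is finite. ∎

### 2.4 Reconstructing a module

**Proposition 2.8.** *Let $X$ be a polynomial VIC-module on which $k!$ is invertible, where $k\ge1$. Suppose that $\Psi_0^{a,b}(X)=0$ unless $a=b\le k$, and set $N_m:=\Psi_0^{m,m}(X)$. Then there are submodules*
$$X=X^0\supseteq X^1\supseteq\dots\supseteq X^{k+1}$$
*with $X^{k+1}$ torsion, and injections $X^m/X^{m+1}\to L_m(N_m)$ with torsion cokernels. Moreover, $\Psi_q^{a,b}(X)=0$ for all $a,b$ and $0<q\le2k$.*

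*Proof.* Suppose we have constructed $X^m$ so that $\Psi_0^{j,j}(X^m)=N_j$ for $m\le j\le k$ and all other groups $\Psi_0^{a,b}(X^m)$ vanish. By (2),
$$\Phi_0^{m,m}(X^m)=N_m,\qquad\Phi_0^{a,b}(X^m)=0\quad\text{for }a+b<2m.\tag{3}$$
The canonical pairing $X^m(W)\otimes T^{m,m}(W)\to\Phi_0^{m,m}(X^m)$ defines a map
$$\pi_W\colon X^m(W)\to\operatorname{Hom}\big(T^{m,m}(W),N_m\big)=T^{m,m}(W)\otimes N_m .$$

*The maps $\pi_W$ are natural in $W$.* This is clear for isomorphisms, so consider an inclusion $W\subset W\oplus W'$. We must show that $x\in X^m(W)$ pairs to zero with every tensor $t\otimes t'$, where $t$ is a tensor on $W$ and $t'$ is a tensor on $W'$ occupying at least one slot. Fix $t'$. The map $x\otimes t\mapsto[x\otimes t\otimes t']$ is natural in $W$, so it factors through a group $\Phi_0^{a,b}(X^m)$ with $a+b<2m$. That group vanishes by (3).

*The map $\pi$ lands in $L_m(N_m)$.* Its image is invariant by construction. Its composite with a contraction is a natural map $X^m\to T^{m-1,m-1}\otimes N_m$. The adjoint of that map factors through $\Phi_0^{m-1,m-1}(X^m)=0$, so the composite is zero.

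*The induction continues.* The composite of $\pi\otimes1$ with evaluation is the canonical pairing. By Corollary 2.6(2), the map $\pi$ is therefore an isomorphism on $\Psi_0^{m,m}$, and it is surjective on every $\Psi_0^{a,b}$. So all groups $\Psi_0^{a,b}(\operatorname{coker}\pi)$ vanish. By (2) and Proposition 2.7(1), the cokernel of $\pi$ is torsion.

Set $X^{m+1}:=\ker\pi$. Since $\Psi_1^{a,b}(L_m(N_m))=0$, the long exact sequence shows that $X^{m+1}$ satisfies the inductive hypothesis.

At the end, all groups $\Psi_0^{a,b}(X^{k+1})$ vanish, so $X^{k+1}$ is torsion. The last claim follows from the filtration and Corollary 2.6(2). ∎

To pass to finite ranks we use the local cohomology $H^j_{\mathfrak m}$ of FI-modules. We need three facts from [CMNR, §2] and [Ba, §2].

- FI-modules presented in finite degrees are closed under kernels, cokernels and extensions.
- Among these modules, the induced ones have no local cohomology.
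- A torsion module among them equals its own $H^0_{\mathfrak m}$ and has no higher local cohomology.

The **local degree** of such a module is the largest degree in which some $H^j_{\mathfrak m}$ is nonzero.

**Proposition 2.9.** *In Proposition 2.8, suppose that the FI-module $X$ is presented in finite degrees and has local degree $\le c$. Then for $n\ge\max\{c+1,2k\}$ we have $X^{k+1}_n=0$ and $X^m_n/X^{m+1}_n=L_m(N_m)_n$ for all $m$.*

*Proof.* Each $T^{a,b}\otimes N$ is an $\mathrm{FI}\sharp$-module generated in degrees $\le a+b$, so it is induced [CEF]. By Lemma 2.4, the module $L_m(N_m)$ is therefore presented in finite degrees and has no local cohomology in degrees $\ge2m$. It follows inductively that every $X^m$ is presented in finite degrees.

Let $Q^m$ be the torsion cokernel of $X^m\to L_m(N_m)$. In degree $n$, the only local cohomology of $X^m/X^{m+1}$ is $H^1_{\mathfrak m}=Q^m_n$. By descending induction on $m$, we get $H^j_{\mathfrak m}(X^m)_n=0$ for $j\ge2$. We also get exact sequences
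$$0\to H^1_{\mathfrak m}(X^{m+1})_n\to H^1_{\mathfrak m}(X^m)_n\to Q^m_n\to0 .$$
Since $H^1_{\mathfrak m}(X)_n=0$, every $Q^m_n$ vanishes. Finally, $X_n^{k+1}\subseteq H^0_{\mathfrak m}(X)_n=0$. ∎

## 3 Congruence subgroups

We write $\mathcal H_j$ for the VIC-module $n\mapsto H_j(\Gamma_n;\mathcal A)$. We use two known results about it.

- It has degree $\le2j$, for every $I$ and $\mathcal A$. For $\mathcal A=\mathbb Z$ this is due to Djament [Dj17]; see also [Ba, §4.3]. The general case follows from the universal coefficient theorem.
- If $\operatorname{sr}(R)\le s$, then it is presented in finite degrees and has local degree $\le4j+2s$ [Ba, §4.3].

### 3.1 The twisted homology

Let $\mathcal E:=\mathcal E(A,\mathbb Z)$. Since $\mathrm{GL}_n(A)=\Gamma_n\rtimes\mathrm{GL}_n(\mathbb Z)$, this category is the Grothendieck construction of the functor $n\mapsto\Gamma_n$ on VIC. So for a VIC-module $T$ with values in free abelian groups, there is a natural quasi-isomorphism
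$$C_*(\mathcal E;T)\simeq C_*\big(\mathrm{VIC};C_*(\Gamma_\bullet)\otimes T\big).\tag{4}$$

**Proposition 3.1.** *We have $B\mathcal E\simeq K(I)$. For every $\mathrm{VIC}(A)$-module $T$, there is a quasi-isomorphism*
$$C_*(\mathcal E;T)\simeq C_*(K(I))\otimes C_*(\mathrm{VIC}(A);T),$$
*natural in $T$ and $I$.*

*Proof.* Block sum makes $\mathcal E$ symmetric monoidal, so $B\mathcal E$ is a connected $H$-space. By Lemma 2.2, the functor $u\colon\mathcal N\to\mathrm{GL}_\infty(\mathbb Z)\times\mathcal E$ induces a homology isomorphism
$$B\mathrm{GL}_\infty(A)\to B\mathrm{GL}(\mathbb Z)^+\times B\mathcal E .$$
The target is a connected $H$-space, so it is the plus construction of the source. Taking homotopy fibers over $B\mathrm{GL}(\mathbb Z)^+$ gives $B\mathcal E\simeq K(I)$.

Let $\delta\colon\mathcal E\to\mathcal E\times\mathrm{VIC}(A)$ and $v\colon\mathcal N\to\mathcal N\times\mathrm{VIC}(A)$ be the graphs of the projections to $\mathrm{VIC}(A)$. Then
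$$(1\times\delta)\circ u=(u\times1)\circ v .$$
Take homology with coefficients in $T$, pulled back to each product from its last factor. The following three functors induce isomorphisms.

- The functor $u$ does, by Lemma 2.2 with $A_0=\mathbb Z$.
- The functor $u\times1$ does, by the same lemma with constant coefficients and the Künneth theorem.
- The functor $v$ does, by Lemma 2.2 with $A_0=A$, because $\mathcal N\to\mathrm{GL}_\infty(A)$ is a homology isomorphism.

Hence $1\times\delta$ induces an isomorphism, and so does its retract $\delta$. The Eilenberg–Zilber theorem finishes the proof. ∎

Combining (4) and Proposition 3.1 with Theorem 2.3 and Corollary 2.6(1), we obtain the following.

**Theorem 3.2.** *For every $I$ and $\mathcal A$ there are first quadrant spectral sequences with*
$$E^2_{q,j}=\Phi^{a,b}_q(\mathcal H_j)\qquad\text{and}\qquad E^2_{q,j}=\Psi^{a,b}_q(\mathcal H_j).$$
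*Both converge to zero if $a\ne b$. If $a=b=m$, they converge respectively to*
$$\operatorname{Ind}_{\mathfrak S_m}^{\mathfrak S_m\times\mathfrak S_m}H_*\big(C_*(K(I))\otimes\Theta(A)^{\otimes m}\otimes\mathcal A\big)\quad\text{and}\quad\operatorname{Ind}_{\mathfrak S_m}^{\mathfrak S_m\times\mathfrak S_m}H_*\big(C_*(K(I))\otimes\overline\Theta(A)^{\otimes m}\otimes\mathcal A\big).$$

### 3.2 Proofs of Theorems A and B

*Proof of Theorem A.* By Theorem 2.3(3), there is a map $\overline\Theta(A)\to B(I)$ that is a homology isomorphism in degrees $\le2k$ after inverting $k!$. So in degrees $j\le k$, the second abutment in Theorem 3.2 is $\operatorname{Ind}_{\mathfrak S_m}^{\mathfrak S_m\times\mathfrak S_m}M_{j,m}$.

We show by induction on $j\le k$ that
$$\Psi_0^{a,b}(\mathcal H_j)\cong\begin{cases}\operatorname{Ind}_{\mathfrak S_m}^{\mathfrak S_m\times\mathfrak S_m}M_{j,m}&\text{if }a=b=m,\\0&\text{if }a\ne b.\end{cases}\tag{5}$$
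Suppose (5) holds for every $j'<j$. Since $M_{j',m}=0$ for $m>j'$, Proposition 2.8 applies to each such $\mathcal H_{j'}$. It gives $E^2_{q,j'}=0$ for $0<q\le2k$ in the second spectral sequence of Theorem 3.2.

Every differential into the position $(0,j)$ starts at a position $(q,j')$ with $j'<j$ and $2\le q\le j+1\le2k$, so it vanishes. The other terms of total degree $j$ vanish as well. Hence $E^2_{0,j}$ equals the abutment in degree $j$, which is (5).

Now apply Proposition 2.8 to $\mathcal H_k$. Since $m!$ is invertible on $M_{k,m}$, in ranks $n\ge2m$ we have
$$L_m\big(\operatorname{Ind}_{\mathfrak S_m}^{\mathfrak S_m\times\mathfrak S_m}M_{k,m}\big)_n\cong\big(T_n^{[m,m]}\otimes M_{k,m}\big)_{\mathfrak S_m}.$$
Passing to the colimit proves the theorem for $n=\infty$. If $\operatorname{sr}(R)\le s$, then Proposition 2.9 with $c=4k+2s$ proves it for $n\ge4k+2s+1$. ∎

*Proof of Theorem B.* Let $U$ be the graded vector space $H_{\le k}(B(I)\otimes\mathbb F)$, and put $\beta:=b-1$. By Theorem A and the Künneth formula, the left side is, modulo $t^{k+1}$, the product of $\kappa(t)$ and the signed graded character of
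$$\bigoplus_{m\le k}\big(T_n^{[m,m]}\otimes U^{\otimes m}\big)_{\mathfrak S_m}.$$
By Lemma 2.4, we may replace $T_n^{[m,m]}$ by the alternating sum of the terms of $C^\bullet_{m,m}$. The character of the coinvariants is an average over $\mathfrak S_m$, so it depends only on the dimensions of the graded pieces of $U$. We may therefore compute over $\mathbb Q$ and sum over all $m$.

A matching of $\{1,\dots,m\}$ with itself is a directed graph whose components are paths and cycles. Each vertex carries a copy of $U$. Each edge is odd, because of the factor $\det(\mathbb Z^\mu)$. The total character is the product of the contribution of the paths and that of the cycles.

A path with $j$ vertices has $j-1$ edges, one free vector slot and one free covector slot. The connected paths therefore have total character
$$\operatorname{tr}(g)\operatorname{tr}(g^{-1})\sum_{j\ge1}(-1)^{j-1}\beta^j=\operatorname{tr}(g)\operatorname{tr}(g^{-1})\Big(1-\frac1{b(t)}\Big).$$
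Disjoint unions of paths form the free graded-commutative algebra on the connected ones. Its character is the exponential in the statement.

Disjoint unions of cycles are permutations, on which $\mathfrak S_m$ acts by conjugation. Attach each edge to its initial vertex, so that each vertex carries $U$ with its parity reversed. A permutation of cycle type $\lambda$ commutes with exactly $m!/|\text{its conjugacy class}|$ permutations. So averaging over $\mathfrak S_m$ and summing over $m$ gives
$$\sum_\lambda\prod_i\big(-\beta(t^{\lambda_i})\big)=\prod_{r\ge1}\frac1{b(t^r)},$$
where $\lambda$ runs over all partitions. ∎

### 3.3 Proofs of Theorems C and D

*Proof of Theorem C.* Take $\mathcal A=\Lambda$. We first show that condition (1) holds if and only if $\mathcal H_j$ is finite for all $j\le k$.

Suppose $(\mathcal H_j)_n$ is finitely generated for large $n$. Since $\mathcal H_j$ is generated in finite degrees, it is finite. Conversely, suppose $\mathcal H_j$ is finite. Its quotient by a suitable finitely generated FI-submodule is torsion and generated in finite degrees. Being also presented in finite degrees, this quotient vanishes in large ranks. So $(\mathcal H_j)_n$ is finitely generated for large $n$. The same then holds for all $n>4j+2s$, because the transition maps are injective above the local degree.

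Suppose that $\mathcal H_j$ is finite for $j\le k$. By Proposition 2.7(2), the first spectral sequence of Theorem 3.2 has finitely generated abutment in degrees $\le k$. For $m=1$ this abutment contains $H_*(K(I);\Lambda)$ and $\operatorname{Tor}^A_*(\mathbb Z,\Lambda)$ as direct summands. This gives (2).

Conversely, assume (2). By Theorem 2.3(3) and the Künneth spectral sequence, all abutments are finitely generated in degrees $\le k$. Let $j\le k$, and suppose that $\mathcal H_{j'}$ is finite for $j'<j$. By Proposition 2.7(2), the rows below the $j$-th consist of finitely generated modules. So $E^2_{0,j}=\Phi_0^{a,b}(\mathcal H_j)$ is finitely generated for all $a,b$. By Proposition 2.7(3), the module $\mathcal H_j$ is finite. ∎

*Proof of Theorem D.* Let $D$ be the cone of $C_*(\Gamma_\bullet(I))\to C_*(\Gamma_\bullet(J))$. It is a complex of VIC-modules with polynomial homology. The map $\Gamma_\infty(I)\to\Gamma_\infty(J)$ is $k$-acyclic exactly when $H_j(D)$ is torsion for $j\le k$.

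We claim that this holds if and only if
$$H_j(\mathrm{VIC};D\otimes T^{b,a})=0\qquad\text{for all }a,b\text{ and all }j\le k .\tag{6}$$
One direction holds because torsion modules have zero homology. For the other, let $j$ be minimal such that $H_j(D)$ is not torsion. Then $H_j(\mathrm{VIC};D\otimes T^{b,a})=\Phi_0^{a,b}(H_j(D))$, which is nonzero for some $a,b$ by Proposition 2.7(1).

By (4), Proposition 3.1 and Theorem 2.3, condition (6) says that
$$C_*(K(I))\otimes\Theta(\mathbb Z\oplus I)^{\otimes m}\to C_*(K(J))\otimes\Theta(\mathbb Z\oplus J)^{\otimes m}$$
is $k$-acyclic for every $m$. Tensor products and retracts of $k$-acyclic maps between such complexes are $k$-acyclic, and each factor contains $\mathbb Z$ as a natural direct summand. So (6) holds if and only if the maps on $C_*(K(-))$ and on $\Theta$ are both $k$-acyclic. By Theorem 2.3(3), the map on $\Theta$ is $k$-acyclic if and only if $B(I)\to B(J)$ is. ∎

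## 4 Applications

In each application the ring $R$ is augmented over $\mathbb Z$ with augmentation ideal $I$, so that $A=R$.

### 4.1 Polynomial rings

*Proof of Corollary E.* We have $\operatorname{sr}(R)\le d+2$ by Bass's bound in terms of Krull dimension. The space $K(I)$ is contractible, by Quillen's homotopy invariance of $K$-theory for regular rings. The Koszul complex gives $\operatorname{Tor}_j^R(\mathbb Z,\mathbb Z)=\bigwedge^j\mathbb Z^d$. Theorem C now gives finite generation.

For $\mathcal A=\mathbb Z[1/k!]$, the modules $M_{k,m}$ are free over $\mathcal A$. So each graded piece in Theorem A is a direct summand of a free $\mathcal A$-module, and there is no $p$-torsion for $p>k$.

Finally, $\kappa=1$ and $b(t)=(1-t)^d$, so $c_j=\binom{j+d-1}{j}$. The rank formula is (1). ∎

### 4.2 Finitely generated commutative rings

*Proof of Corollary F.* The ring $R$ is noetherian of finite Krull dimension. So it has finite stable rank, and the groups $\operatorname{Tor}_j^R(\mathbb Z,\mathbb Z)$ are finitely generated. By Theorem C and the first paragraph of its proof, the stated finiteness is equivalent to finite generation of $H_j(K(I);\mathbb Z)$ for $j\le k$.

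Since $K(I)$ is a connected $H$-space, Serre's theory shows that this is equivalent to finite generation of $K_j(I)$ for $1\le j\le k$. We conclude because $K_j(R)=K_j(\mathbb Z)\oplus K_j(I)$, and $K_j(\mathbb Z)$ is finitely generated by Quillen's theorem. ∎

### 4.3 Group rings

*Proof of Corollary G.* For any group $G$, the complex $B(I_G)$ computes the reduced integral homology of $G$. Knot complements are aspherical, so the abelianization $G\to\mathbb Z$ is a homology isomorphism. Hence it induces a quasi-isomorphism on $B(-)$.

By Waldhausen [Wa], the assembly map $BG_+\wedge\mathbf K(\mathbb Z)\to\mathbf K(\mathbb Z[G])$ of $K$-theory spectra is an equivalence for knot groups and for the infinite cyclic group. So abelianization also induces an equivalence on $K(-)$. Now apply Theorem D for every $k$. ∎
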